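\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sU}{\mathsf{U}^2}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Id}{\mathrm{Id}}
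\newcommand{\hn}{\frac n2}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Incompressible elastic equations at critical regularity]{Large data well-posedness and sharp ill-posedness for incompressible neo-Hookean elastic equations at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the incompressible neo-Hookean equations on $\R^n$, $n\ge2$, are locally well-posed for data of arbitrary size in the scaling-critical space $\dot B^{\hn+1}_{2,1}\times\dot B^{\hn}_{2,1}$. They are also well-posed in $H^{s+1}\times H^s$ for every $s>\hn$, on a time interval depending only on the norm of the data. Large data were previously treated by H.~Zhang for $s>\frac{n+1}2$, $n=2,3$. Below this exponent, the theorems of H.~Zhang and of Z.~Zhang--Zhou require small data. We also show that the threshold is sharp. Norm inflation occurs for $0<s<\hn$. If $n\ge3$, it occurs at $s=\hn$ as well, and in every critical Besov space $B^{\hn+1}_{2,q}\times B^{\hn}_{2,q}$ with $q>1$. For $n=2$ and $s=1$, the solution map is not uniformly continuous near the origin.
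\end{abstract}

\maketitle

\section{Introduction}
We determine how much regularity is needed to solve the incompressible neo-Hookean equations with large initial data. We begin with the two formulations of the system. Both are derived in \cite{AK,Z}.

\subsection{The equations in Lagrangian coordinates}
Let $x(t,y)=y+U(t,y)$ be the position at time $t$ of the particle labelled by $y\in\R^n$. Put
\[
G=\nabla U,\qquad G^{ia}=\partial_aU^i,\qquad F=\Id+G,\qquad \Box=\partial_t^2-\Delta_y,\qquad \partial=(\partial_t,\nabla).
\]
For the stored energy $\frac12|F|^2$, the displacement $U$ and the pressure $p$ satisfy
\begin{equation}\label{eq}
\Box U+F^{-T}\nabla p=0,\qquad \det F=1.
\end{equation}
We prescribe
\begin{equation}\label{data}
(U,\partial_tU)|_{t=0}=(U_0,v_0).
\end{equation}
Let $F^\sharp$ denote the adjugate matrix. It is a polynomial in $F$, and it equals $F^{-1}$ when $\det F=1$. The data are called \emph{admissible} if they are compatible with the constraint:
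\begin{equation}\label{adm}
\det(\Id+\nabla U_0)=1,\qquad \tr\big((\Id+\nabla U_0)^\sharp\,\nabla v_0\big)=0.
\end{equation}
If $(U,p)$ solves \eqref{eq}, then so does
\begin{equation}\label{scal}
U_\rho(t,y)=\rho^{-1}U(\rho t,\rho y),\qquad p_\rho(t,y)=p(\rho t,\rho y),\qquad\rho>0.
\end{equation}
The critical exponent for data in $H^{s+1}\times H^s$ is therefore $s=\hn$.

\subsection{The equations in Eulerian coordinates}
Let $\bar v$, $\bar F_a$ and $\bar p$ be $\partial_tx$, $\partial_ax$ and $p$, regarded as functions of $(t,x)$. With summation over repeated indices, \eqref{eq} becomes
\begin{equation}\label{eul}
\begin{cases}
\partial_t\bar v+\bar v\cdot\nabla_x\bar v-\bar F_a\cdot\nabla_x\bar F_a+\nabla_x\bar p=0,\\
\partial_t\bar F_a+\bar v\cdot\nabla_x\bar F_a-\bar F_a\cdot\nabla_x\bar v=0,\\
\dv_x\bar v=\dv_x\bar F_a=0.
\end{cases}
\end{equation}
The last two lines hold for every smooth family of volume preserving diffeomorphisms. We use \eqref{eq} for well-posedness and \eqref{eul} for ill-posedness.

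\subsection{Previous results}
For $s>\hn+1$, local well-posedness follows from the energy method; see Ebin--Saxton \cite{ES} and \cite[Theorem 2.1]{AK}. Small, smooth and decaying data give global solutions, by Sideris--Thomases \cite{ST} for $n=3$ and by Lei \cite{Lei} and Wang \cite{Wang} for $n=2$.

Andersson and Kapitanski \cite{AK} went below the classical exponent by means of Strichartz estimates. They reached $s>\frac74$ for $n=2$ and $s>2$ for $n=3$, under an extra condition on the vorticities. H.~Zhang \cite{Z} then found that the pressure is driven by the null form
\[
Q_0(f,g)=\partial_tf\,\partial_tg-\nabla f\cdot\nabla g .
\]
For $n=2,3$, the paper \cite{Z} obtains local well-posedness for large data when $s>\frac{n+1}2$, and for small data when $s>\hn$. Z.~Zhang and Zhou \cite{ZZ} proved global well-posedness for small data in $\dot B^{\hn+1}_{2,1}\times\dot B^{\hn}_{2,1}$, $n\ge2$. They used the spaces of Candy and Herr \cite{CH} for the division problem of wave maps, a problem first solved by Tataru \cite{Ta}. We know of no large data theorem for $s\le\frac{n+1}2$, and of no earlier ill-posedness theorem for \eqref{eq}.

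The difficulty with large data lies in the pressure. It solves an elliptic system whose coefficients depend on $F$. Near the critical exponent, this system has to be inverted in a space-time norm adapted to the light cone in the variables $(t,y)$. In \cite{Z,ZZ} it is treated as a perturbation of the system for $F=\Id$, and shortening the time interval does not make that perturbation small.

We invert the system exactly at a time independent, low frequency truncation of the initial deformation. The main point is that the inverse, conjugated by the half-wave group, is a Lipschitz function of time. It therefore acts on the spaces of \cite{CH}, with a bound depending only on the critical norm of the data (Proposition \ref{key}). Splitting critical data into a large smooth part and a small tail is a familiar device; see for instance Danchin \cite{Da}. We take the null form from \cite{Z}, and the cancellation in the curl equation and the choice of function spaces from \cite{ZZ}. We drop the constraint during the iteration and recover it from a free wave equation for the Jacobian, as Giardi \cite{Gi} does for ideal magnetohydrodynamics.

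Our counterexamples are built from azimuthal shears, which are classical deformations in finite elasticity. A large angle of rotation creates high frequencies, as the large phase does in Christ--Colliander--Tao \cite{CCT}. Almost two-dimensional flows were used for supercritical norm inflation in fluids by Luo \cite{Luo}. At the critical exponent we first compress the material strongly in two directions. Spreading the compression over many scales makes it small in the critical Sobolev norm, in the spirit of the large Lagrangian deformation of Bourgain--Li \cite{BL}. In the compressed region, a small velocity produces a large rotation. The argument for $n=2$, $s=1$ is analogous to that of D'Ancona--Georgiev \cite{DG} for wave maps.

\subsection{Statement of the results}
Solutions are taken in the class $X(I)$ defined in \eqref{X} below. Its elements are $C^1$ and have second derivatives in $C(I;L^n)$, so \eqref{eq} holds almost everywhere. We start with large data at the critical regularity.

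\begin{theorem}\label{thm1}
Let $n\ge2$, and let $(U_0,v_0)$ be admissible with $\nabla U_0,v_0\in\dot B^{\hn}_{2,1}(\R^n)$. Then \eqref{eq}--\eqref{data} has a solution $U$ on a maximal interval $[0,T^*)$, $0<T^*\le\infty$. For each $T<T^*$, it is the unique solution in $X([0,T])$. Moreover:
\begin{enumerate}
\item[(a)] For every $M\ge1$ there is $\varepsilon=\varepsilon(n,M)>0$ with the following property. If $\Lambda\in2^{\mathbb Z}$ and
\[
\|(\nabla U_0,v_0)\|_{\dot B^{n/2}_{2,1}}\le M,\qquad \|P_{>\Lambda}(\nabla U_0,v_0)\|_{\dot B^{n/2}_{2,1}}\le\varepsilon,
\]
then $T^*>\varepsilon^2/\Lambda$.
\item[(b)] For every $T<T^*$ there are $c,C>0$ with the following property. If $(U_1,v_1)$ is admissible and $d:=\|(\nabla U_1-\nabla U_0,v_1-v_0)\|_{\dot B^{n/2}_{2,1}}\le c$, then its solution $V$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\|\partial(U-V)(t)\|_{\dot B^{n/2}_{2,1}}\le Cd .
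\]
\end{enumerate}
\end{theorem}

\begin{remark}
Every datum satisfies the hypotheses of (a) for some $M$ and $\Lambda$. A datum of norm at most $\varepsilon(n,1)$ satisfies them for all $\Lambda$, so that $T^*=\infty$. Thus Theorem \ref{thm1} contains the small data global existence of \cite{ZZ}.
\end{remark}

In subcritical Sobolev spaces, the time of existence depends only on the norm.

\begin{theorem}\label{thm2}
Let $n\ge2$, $s>\hn$ and $R>0$. There are $T,C>0$, depending only on $n,s,R$, such that the following holds. If $(U_0,v_0)$ is admissible and $\|U_0\|_{H^{s+1}}+\|v_0\|_{H^s}\le R$, then $T^*>T$ and
\[
U\in C([0,T^*);H^{s+1})\cap C^1([0,T^*);H^s).
\]
Any two such solutions $U,V$ satisfy
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|(U-V,\partial_tU-\partial_tV)(t)\|_{H^{s+1}\times H^s}\le C\|(U-V,\partial_tU-\partial_tV)(0)\|_{H^{s+1}\times H^s}.
\end{equation}
\end{theorem}

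\begin{remark}
Theorem \ref{thm2} lowers the exponent in \cite[Theorem 1.1]{Z} by $\frac12$, removes the smallness assumption from \cite[Theorem 1.2]{Z}, and holds in all dimensions $n\ge2$. Taking $V=0$ in \eqref{lip} gives the energy estimate.
\end{remark}

The last theorem shows that the exponents above cannot be improved. Recall that $H^s=B^s_{2,2}\subset\dot B^s_{2,\infty}$ for $s>0$.

\begin{theorem}\label{thm3}
Let $\delta>0$.
\begin{enumerate}
\item[(a)] Assume that either
\[
n\ge2,\quad0<s<\tfrac n2,\quad1\le q\le\infty,\qquad\text{or}\qquad n\ge3,\quad s=\tfrac n2,\quad1<q\le\infty.
\]
Then there are admissible data $U_0,v_0\in C_c^\infty(\R^n)$ and a time $0<t_*<\min\{\delta,T^*\}$ such that
\[
\|U_0\|_{B^{s+1}_{2,q}}+\|v_0\|_{B^s_{2,q}}<\delta,\qquad
\|U(t_*)\|_{\dot B^{s+1}_{2,\infty}}>\frac1\delta,\qquad\|\partial_tU(t_*)\|_{\dot B^{s}_{2,\infty}}>\frac1\delta .
\]
\item[(b)] Let $n=2$. There are global smooth solutions $U_k,V_k$, with data in $C_c^\infty$ of $H^2\times H^1$ norm less than $\delta$, such that
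\[
\|(U_k-V_k,\partial_tU_k-\partial_tV_k)(0)\|_{H^2\times H^1}\to0,\qquad
\inf_k\|(U_k-V_k)(t_k)\|_{\dot H^2}>0
\]
for some times $t_k\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $s>0$, the conclusion of Theorem \ref{thm2} therefore holds if and only if $s>\hn$. The restriction $s>0$ in (a) is natural, because $\|\partial U(t)\|_{L^2}$ is conserved. For $n\ge3$, the Besov index $1$ in Theorem \ref{thm1} and in \cite{ZZ} cannot be increased. In particular, small data in the critical Sobolev space need not stay small, in contrast with wave maps into spheres \cite{Tao}. For $n=2$ and $s=1$ we prove only the weaker statement (b). We do not know whether norm inflation occurs there.
\end{remark}

\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$, and subscripts indicate further dependence of $C$. Let $D=|\nabla|$, $\QQ=\nabla\Delta^{-1}\dv$ and $\PP=1-\QQ$. For $\lambda\in2^{\mathbb Z}$, let $P_{\le\lambda}$ be the usual smooth cutoff to $|\xi|\le2\lambda$, and put
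\[
P_{>\lambda}=1-P_{\le\lambda},\qquad P_\lambda=P_{\le\lambda}-P_{\le\lambda/2},\qquad\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}.
\]
Besov spaces are as in \cite{BCD}. We abbreviate
\[
\dot B^\sigma=\dot B^\sigma_{2,1},\qquad\cE=\dot B^{\hn-2}_{2,\infty},\qquad H^\infty=\textstyle\bigcap_mH^m .
\]
Elements of $\dot B^{\hn}$ have integrable Fourier transform, and $\dot B^{\hn-1}\subset L^n$.

An atom is a step function $\sum_{j=1}^J\mathbf 1_{[t_j,t_{j+1})}f_j$ with $-\infty<t_1<\dots<t_{J+1}=\infty$ and $\sum_j\|f_j\|_{L^2}^2\le1$. The Banach space $\sU$ consists of the sums $\sum c_ka_k$ of atoms $a_k$ with $\sum|c_k|<\infty$, and its norm is the infimum of $\sum|c_k|$. For a compact interval $I$ we set
\[
[g]_I=\Big\|\int_{I\cap(-\infty,t]}g(\tau)\,d\tau\Big\|_{\sU},\qquad
\sn_\lambda(f)=\sum_\pm[e^{\pm itD}P_\lambda f]_I,\qquad
\|f\|_{N^\sigma(I)}=\sum_\lambda\lambda^\sigma\sn_\lambda(f).
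\]
The solution class is
\begin{equation}\label{X}
X(I)=\big\{U:\ \partial U\in C(I;\dot B^{\hn}),\ \ \Box U\in C(I;\dot B^{\hn-1}),\ \ \|\Box U\|_{N^{n/2}(I)}<\infty\big\}.
\end{equation}
The quantity $\|\Box U\|_{N^{n/2}}$ is invariant under time translations, and under \eqref{scal} for dyadic $\rho$.

To treat critical and subcritical data together, we fix $\gamma\ge0$ and $0<\theta\le1$. For a nonnegative sequence $(c_\lambda)$ let
\[
\|c\|_\ell=\sum_\lambda c_\lambda+\Big(\sum_\lambda(\theta\lambda)^{2\gamma}c_\lambda^2\Big)^{1/2},
\]
where the second term is omitted if $\gamma=0$. On $I=[0,1]$ we define
\begin{gather*}
\|f\|_{\cB^\sigma}=\big\|\big(\lambda^\sigma\|P_\lambda f\|_{L^2}\big)\big\|_\ell,\qquad
\|f\|_{\cN^\sigma}=\big\|\big(\lambda^\sigma\sn_\lambda(f)\big)\big\|_\ell,\\
\|u\|_{\cS}=\|u(0)\|_{\cB^{n/2}}+\|\partial_tu(0)\|_{\cB^{n/2-1}}+\|\Box u\|_{\cN^{n/2-1}},\\
|U|_X=\|\partial U(0)\|_{\cB^{n/2}}+\|\Box U\|_{\cN^{n/2}}.
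\end{gather*}
The space $\cS$ consists of the $u$ with $(u,\partial_tu,\Box u)\in C(I;\dot B^{\hn}\times\dot B^{\hn-1}\times\cE)$ and $\|u\|_\cS<\infty$. Constants may depend on $n$ and $\gamma$, but \emph{never on $\theta$}.

\subsection{Organization of the paper}
Section 2 contains the reformulation of \eqref{eq}, the results that we quote, and seven propositions. The first four are used for well-posedness and the last three for ill-posedness. The theorems are proved in Section 3.

\section{Preliminaries}
This section collects the tools for all three theorems.

\subsection{Reformulation of system \eqref{eq}}
Let $\nabla U\in\dot B^{\hn}$. We do not assume that $\det F=1$. For a vector field $h$, define
\begin{equation}\label{L1}
\cL_Uh=\PP(F^Th)+\QQ(F^\sharp h).
\end{equation}
Since $\partial_bF^{ia}=\partial_aF^{ib}$ and $\partial_a(F^\sharp)^{ai}=0$, we also have
\begin{equation}\label{L2}
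(\cL_Uh)^a=\Delta^{-1}\partial_b\big(F^{ia}\partial_bh^i-F^{ib}\partial_ah^i\big)+\Delta^{-1}\partial_a\big((F^\sharp)^{bi}\partial_bh^i\big).
\end{equation}
For $U\in X(I)$, let $Q_0(F^\sharp,U)$ be the vector field with components $Q_0((F^\sharp)^{ai},U^i)$, and put
\begin{equation}\label{Gam}
\Gamma(U)=\QQ\,Q_0(F^\sharp,U)=\nabla\Delta^{-1}Q_0\big((F^\sharp)^{ai},G^{ia}\big).
\end{equation}
Thus $\cL_Uh$ and $\Gamma(U)$ are finite sums of Fourier multipliers, homogeneous of degree $-1$, applied to terms of the form
\begin{equation}\label{struct}
c(G)\,\partial_bh^i\qquad\text{and}\qquad c(G)\,Q_0(G^{ia},G^{jb}),
\end{equation}
respectively. Here and below $c(G)$ stands for a polynomial of degree less than $n$ in the entries of $G$.

From $\partial\det F=\dv(F^\sharp\partial U)$ we obtain
\begin{equation}\label{boxdet}
\Box\det F=\dv\big(F^\sharp\Box U+Q_0(F^\sharp,U)\big).
\end{equation}
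The identities \eqref{Gam} and \eqref{boxdet} hold for $U\in X(I)$ by mollification, since $\partial U$ is continuous and $\partial^2U\in L^2_{\rm loc}$. Formula \eqref{L2} extends from smooth $h$ to $h\in\dot B^{\hn-1}$ by Lemma \ref{prod} below.

For $U\in X(I)$ with admissible data, \eqref{eq} is equivalent to
\begin{equation}\label{red}
\cL_U\Box U+\Gamma(U)=0.
\end{equation}
Indeed, the $\PP$ component of \eqref{red} says that $F^T\Box U$ is a gradient. By \eqref{boxdet}, the $\QQ$ component says that $\Box(\det F-1)=0$. By \eqref{adm}, this holds if and only if $\det F=1$.

\subsection{Useful lemmas}
The following product laws come from Bony's decomposition.

\begin{lemma}[{\cite[Theorems 2.47 and 2.52]{BCD}}]\label{prod}
Let $n\ge2$. If $|\sigma|<\hn$ and $1\le q\le\infty$, or if $(\sigma,q)$ is $(\hn,1)$ or $(-\hn,\infty)$, then
\[
\|af\|_{\dot B^\sigma_{2,q}}\lesssim\|a\|_{\dot B^{n/2}}\|f\|_{\dot B^\sigma_{2,q}}.
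\]
Moreover, $\|fg\|_{\cE}\lesssim\|f\|_{\dot B^{n/2-1}}\|g\|_{\dot B^{n/2-1}}$.
\end{lemma}

Let $S^{\hn}$ be the space of $u\in C_b(\R;\dot B^{\hn})$ such that each $\partial_tP_\lambda u$ is continuous in $L^2$ and
\[
\|u\|_{S^{n/2}}=\sum_\lambda\lambda^{\hn}\sum_\pm\big\|e^{\pm itD}P_\lambda(u\pm iD^{-1}\partial_tu)\big\|_{\sU}<\infty .
\]
Put $\Box^{-1}f(t)=\mathbf 1_{t\ge0}\int_0^tD^{-1}\sin((t-\tau)D)f(\tau)\,d\tau$. The next lemma is our only source of bilinear estimates for waves. It is recorded in this summed form in \cite[Corollary 3.2]{ZZ}.

\begin{lemma}[{\cite[Lemma 2.1, Theorem 2.2 and Section 2.3]{CH}}]\label{CHl}
Let $n\ge2$. The free wave with data $(f,g)$ agrees for $t\ge0$ with an element of $S^{\hn}$ of norm $\lesssim\|f\|_{\dot B^{n/2}}+\|g\|_{\dot B^{n/2-1}}$. For $u,w\in S^{\hn}$,
\[
\|uw\|_{S^{n/2}}\lesssim\|u\|_{S^{n/2}}\|w\|_{S^{n/2}}.
\]
If in addition $\Box P_\lambda w\in L^1_{\rm loc}(\R;L^2)$ for all $\lambda$, then
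\[
\|\Box^{-1}(u\,\Box w)\|_{S^{n/2}}\lesssim\|u\|_{S^{n/2}}\|w\|_{S^{n/2}}.
\]
\end{lemma}

\begin{lemma}[{\cite[Section 2.1 and Theorem 2.1]{AK}}]\label{class}
Let $n\ge2$, and let $U_0,v_0\in H^\infty$ be admissible. With the corresponding data, \eqref{eul} has a unique maximal solution $(\bar v,\bar F-\Id)\in C([0,T_c);H^\infty)$. If $T_c<\infty$, then $\int_0^{T_c}\|\nabla_x(\bar v,\bar F)\|_{L^\infty}dt=\infty$. The flow of $\bar v$ starting from $y+U_0(y)$ solves \eqref{eq}--\eqref{data}.
\end{lemma}

We call this solution the \emph{classical solution}. Its displacement lies in $C^\infty([0,T_c);H^\infty)$.

\subsection{Some propositions}
We first record how operators act on the norms $[\,\cdot\,]_I$.

\begin{proposition}\label{U2}
Let $g\in L^1(I;L^2)$, and let $J\subset I$ be a compact interval. Then
\begin{equation}\label{U2a}
\Big\|\int_Jg\,dt\Big\|_{L^2}\le[g]_J\le2[g]_I\lesssim\|g\|_{L^1(I;L^2)}.
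\end{equation}
If $I=[0,1]$ and $A(t)$ is a Lipschitz family of bounded operators on $L^2$, then
\begin{equation}\label{U2b}
[Ag]_I\le2\big(\|A(0)\|+\operatorname{Lip}A\big)[g]_I .
\end{equation}
\end{proposition}

\begin{proof}
Atoms are bounded by $1$ in $L^\infty L^2$, which gives the first inequality. The map $H\mapsto H(\min\{\cdot,b\})$ sends atoms to atoms. Hence
\begin{equation}\label{stop}
\|H(\min\{\cdot,b\})-H(\min\{\cdot,a\})\|_{\sU}\le2\|H\|_{\sU},
\end{equation}
which gives the second. The third holds because right-continuous functions of bounded variation that vanish at $-\infty$ embed in $\sU$; see \cite[Section 2]{HHK}.

For a constant operator $A$ we have $[Ag]_J\le\|A\|[g]_J$, as one sees on atoms. For a Lipschitz family, put $t_j=j/k$ and
\[
A_k(t)=A(0)+\sum_{j=1}^{k-1}\big(A(t_j)-A(t_{j-1})\big)\mathbf 1_{[t_j,1]}(t).
\]
By \eqref{U2a}, $[A_kg]_I$ is bounded by the right side of \eqref{U2b}. Since $A_kg\to Ag$ in $L^1(I;L^2)$, \eqref{U2b} follows.
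\end{proof}

From now on $I=[0,1]$, unless another interval is named. We have
\begin{equation}\label{half}
\partial_t\big(e^{\pm itD}P_\lambda(u\pm iD^{-1}\partial_tu)\big)=\pm ie^{\pm itD}D^{-1}P_\lambda\Box u .
\end{equation}
Together with \eqref{U2a} and Minkowski's inequality, this gives
\begin{equation}\label{lin}
\begin{gathered}
\|f\|_{\cN^\sigma}\lesssim\|f\|_{L^1(I;\cB^\sigma)},\qquad
\sup_{t\in I}\|\partial u(t)\|_{\cB^{n/2-1}}\lesssim\|u\|_\cS,\\
\sup_{t\in I}\|\partial U(t)\|_{\cB^{n/2}}+\|\nabla U\|_\cS\lesssim|U|_X .
\end{gathered}
\end{equation}
The dyadic series converge uniformly in $t$. In particular, suppose that $h\in C(I;\dot B^{\hn-1})$ has finite $\cN^{\hn}$ norm and that $\partial U(0)\in\cB^{\hn}$. Then the solution of $\Box U=h$ belongs to $X(I)$, and $\partial U\in C(I;\cB^{\hn})$.

\begin{proposition}\label{bil}
For $u,w\in\cS$, $f\in C(I;\cE)$, $a\in\cB^{\hn}$ and $b\in\cB^{\hn-1}$,
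\begin{align}
\|uf\|_{\cN^{n/2-1}}&\lesssim\|u\|_\cS\|f\|_{\cN^{n/2-1}},\label{b1}\\
\|Q_0(u,w)\|_{\cN^{n/2-1}}&\lesssim\|u\|_\cS\|w\|_\cS,\label{b2}\\
\|ab\|_{\cB^{n/2-1}}&\lesssim\|a\|_{\cB^{n/2}}\|b\|_{\cB^{n/2-1}}.\label{b3}
\end{align}
\end{proposition}

\begin{proof}
Suppose first that $\gamma=0$ and that each factor is a single dyadic block. By \eqref{half},
\[
\|\Box^{-1}(\mathbf 1_If)\|_{S^{n/2}}\approx\|f\|_{N^{n/2-1}(I)}.
\]
By Lemma \ref{CHl}, $u$ therefore has an extension to $\R$ with $S^{\hn}$ norm $\lesssim\|u\|_\cS$. The last estimate of Lemma \ref{CHl}, applied to this extension and to $\Box^{-1}(\mathbf 1_If)$, gives \eqref{b1}. The algebra property, \eqref{half} and \eqref{stop} give $\|\Box(uw)\|_{N^{n/2-1}(I)}\lesssim\|u\|_\cS\|w\|_\cS$. Then \eqref{b2} follows from \eqref{b1} and
\[
2Q_0(u,w)=\Box(uw)-u\Box w-w\Box u .
\]
Estimate \eqref{b3} is contained in Lemma \ref{prod}.

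In general, decompose both factors. Let $(a_\mu)$ and $(b_\nu)$ be the dyadic sequences that define their norms, and let $(c_\lambda)$ be that of the output. After $P_\lambda$ is applied, the double series converges absolutely in $L^1(I;L^2)$, or in $L^2$ for \eqref{b3}, by Bernstein's inequality. The pair $(\mu,\nu)$ contributes a sequence of $\ell^1$ norm $\lesssim a_\mu b_\nu$, supported in $\lambda\le8\max\{\mu,\nu\}$. Therefore
\[
\|c\|_{\ell^1}\lesssim\|a\|_{\ell^1}\|b\|_{\ell^1},\qquad
c_\lambda\lesssim\|b\|_{\ell^1}\sum_{\mu\ge\lambda/8}a_\mu+\|a\|_{\ell^1}\sum_{\nu\ge\lambda/8}b_\nu .
\]
If $\gamma>0$, multiply the second inequality by $(\theta\lambda)^\gamma$ and use Young's inequality for sequences. We obtain $\|c\|_\ell\lesssim\|a\|_\ell\|b\|_\ell$.
\end{proof}

We turn to the operator $\cL_U$ at a fixed time. Let
\[
\cH=\dot H^{-\frac12}\cap\dot H^{\frac{n+1}2}\subset L^2 .
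\]
Let $\fA$ be the Banach algebra of linear operators on $\cH$ that are bounded for each of these two norms separately. Its norm is the larger of the two operator norms. Every $\cK\in\fA$ satisfies
\begin{equation}\label{off}
\|P_\lambda\cK\tilde P_\mu\|_{L^2\to L^2}\lesssim\|\cK\|_\fA\Big(\frac\mu\lambda\Big)^\sigma\min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^{\frac12},\qquad0\le\sigma\le\hn .
\end{equation}
Hence $\cK$ extends from the dense subspace $\cH$ to a bounded operator on $\dot B^{\hn-1}$. By Schur's test, the extension obeys
\begin{equation}\label{KH}
\|\cK f\|_{\dot H^\sigma}\lesssim\|\cK\|_\fA\|f\|_{\dot H^\sigma},\qquad0\le\sigma\le\hn .
\end{equation}

\begin{proposition}\label{ell}
Let $U,V$ be independent of $t$, with $\|\nabla U\|_{\dot B^{n/2}},\|\nabla V\|_{\dot B^{n/2}}\le M$. Then $\cL_U\in\fA$ and
\begin{equation}\label{Ldiff}
\|\cL_U-\cL_V\|_\fA\lesssim_M\|\nabla U-\nabla V\|_{\dot B^{n/2}}.
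\end{equation}
If $\det(\Id+\nabla U)=1$, then $\cL_U$ is invertible in $\fA$, and $\|\cL_U^{-1}\|_\fA\lesssim_M1$.
\end{proposition}

\begin{proof}
To prove \eqref{Ldiff}, apply Lemma \ref{prod} to \eqref{L1} with $\sigma=-\frac12$ and to \eqref{L2} with $\sigma=\frac{n-1}2$. Since $\cL_0$ is the identity, $\cL_U\in\fA$.

Now let $\det F=1$. Both $F$ and $F^{-1}=F^\sharp$ are bounded and continuous. By Hadamard's theorem, $x=y+U(y)$ is a bi-Lipschitz $C^1$ diffeomorphism. The operator $\cC g=g\circ x$ is unitary on $L^2$. We claim that
\begin{equation}\label{comp}
\|\cC g\|_{\dot H^\sigma}\approx_M\|g\|_{\dot H^\sigma},\qquad g\in L^2,\quad\sigma=-\tfrac12,\,0,\,\tfrac12,\dots,\tfrac{n+1}2 .
\end{equation}
For $\sigma=\frac12$, change variables in the double integral that defines the norm. For $\sigma=-\frac12$, use duality. For $\sigma\ge1$, use $\nabla\cC g=F^T\cC\nabla g$ and induction: by Lemma \ref{prod}, both $F^T$ and $F^{-T}$ are multipliers of $\dot H^{\sigma-1}$.

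By the chain rule, $F^T\cC$ maps the gradient fields in $L^2$ onto themselves. Its inverse adjoint $F^{-1}\cC$ therefore maps the divergence free fields onto themselves. If $h\in L^2$ and $\cL_Uh=0$, then $\cC^{-1}h$ is both a gradient and divergence free, so $h=0$. Given $f\in\cH$, put
\begin{equation}\label{inv}
h=\cC\bar h,\qquad\bar h=\PP\,\cC^{-1}(F^{-T}f)+\QQ\,\cC^{-1}(Ff).
\end{equation}
Then
\[
F^Th-f=F^T\cC\,\QQ\,\cC^{-1}(Ff-F^{-T}f),\qquad F^{-1}h-f=F^{-1}\cC\,\PP\,\cC^{-1}(F^{-T}f-Ff).
\]
The first field is a gradient and the second is divergence free. Hence $\cL_Uh=f$.

By \eqref{inv}, \eqref{comp} and Lemma \ref{prod}, $\|h\|_{\dot H^{-1/2}}\lesssim_M\|f\|_{\dot H^{-1/2}}$. Next, regard $\curl$ as an antisymmetric matrix. The change of variables formulas for the divergence and for the exterior derivative give, in the sense of distributions,
\[
\dv\bar h=\cC^{-1}\dv f,\qquad\curl\bar h=\cC^{-1}\big(F^{-T}(\curl f)F^{-1}\big).
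\]
Both right sides have $\dot H^{\frac{n-1}2}$ norm $\lesssim_M\|f\|_{\dot H^{(n+1)/2}}$. This bounds $\bar h$ in $\dot H^{\frac{n+1}2}$, and \eqref{comp} transfers the bound to $h$.
\end{proof}

The next proposition removes the need for small data.

\begin{proposition}\label{key}
Let $U_*$ be independent of $t$. Assume that $\nabla U_*$ has Fourier support in $\{|\xi|\le2\kappa\}$, that $\cL_{U_*}$ has an inverse $\cK\in\fA$, and that
\[
\|\nabla U_*\|_{\dot B^{n/2}}+\|\cK\|_\fA\le M .
\]
If $\kappa$ is small in terms of $n,\gamma,M$, then
\[
\|\cK f\|_{\cN^{n/2}}\lesssim_M\|f\|_{\cN^{n/2}}\qquad\text{for all }f\in C(I;\dot B^{\hn-1}).
\]
\end{proposition}

\begin{proof}
For $\varrho\ge1$ and $|t|\le1$, put
\[
w(r)=\min\{(1+\theta r)^\gamma,\varrho\},\qquad m_t(r)=e^{itr}w(r),\qquad\cL(t)=m_t(D)\,\cL_{U_*}\,m_t(D)^{-1}.
\]
Since $m_t$ and $1/m_t$ are bounded, $\cL(t)$ has the inverse $\cK(t)=m_t(D)\cK m_t(D)^{-1}$ in $\fA$. The function $\log w$ is $\gamma$-Lipschitz. So for $|\xi-\eta|\le2n\kappa$ we have, uniformly in $\varrho$,
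\[
\Big|\frac{m_t(|\xi|)}{m_t(|\eta|)}-1\Big|\lesssim\kappa,\qquad
\Big|\frac{m_t(|\xi|)}{m_t(|\eta|)}-\frac{m_{t'}(|\xi|)}{m_{t'}(|\eta|)}\Big|\lesssim\kappa|t-t'| .
\]
Each coefficient in \eqref{L1} and \eqref{L2} is a constant plus a function $a$ with $\|a\|_{\dot B^{n/2}}\lesssim_M1$ and Fourier support in $\{|\xi|\le2n\kappa\}$. The Fourier transform of
\[
m_t(D)\big(a\,m_t(D)^{-1}g\big)-ag
\]
is bounded pointwise by $C\kappa\,|\hat a|*|\hat g|$. The difference between two times is bounded in the same way, with the extra factor $|t-t'|$. The norms in Lemma \ref{prod} depend only on the modulus of the Fourier transform. Hence the proof of \eqref{Ldiff} gives
\[
\|\cL(t)-\cL_{U_*}\|_\fA\lesssim_M\kappa,\qquad\|\cL(t)-\cL(t')\|_\fA\lesssim_M\kappa|t-t'| .
\]
For small $\kappa$, a Neumann series gives $\|\cK(t)\|_\fA\le2M$. The identity
\[
\cK(t)-\cK(t')=\cK(t)\big(\cL(t')-\cL(t)\big)\cK(t')
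\]
then gives $\|\cK(t)-\cK(t')\|_\fA\lesssim_M|t-t'|$.

Now write
\[
e^{\pm itD}P_\lambda\cK f=\sum_\mu A_{\lambda\mu}(\pm t)\,e^{\pm itD}P_\mu f,\qquad
A_{\lambda\mu}(t)=w(D)^{-1}P_\lambda\cK(t)\tilde P_\mu\,w(D).
\]
The series converges in $C(I;L^2)$. We bound $A_{\lambda\mu}(0)$ and $\operatorname{Lip}A_{\lambda\mu}$ by \eqref{off} with $\sigma=\hn$, and apply \eqref{U2b}. This yields
\[
w(\lambda)\lambda^{\hn}\sn_\lambda(\cK f)\lesssim_M\sum_\mu\min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^{\frac12}w(\mu)\mu^{\hn}\sn_\mu(f).
\]
The choice $\varrho=1$ gives the $\ell^1$ bound. Letting $\varrho\to\infty$ gives the $\ell^2$ bound with weight $(1+\theta\lambda)^\gamma$. Together they prove the proposition.
\end{proof}

The remaining propositions are used only for Theorem \ref{thm3}. Write $y=(y',y'')\in\mathbb C\times\R^{n-2}$ and $r=|y'|$, and split vectors and derivatives in the same way. If $n=2$, there is no $y''$. We fix the integer
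\[
m=n+1 .
\]
Let $\phi(t,y)$ be a smooth real function that depends only on $(t,r,y'')$. Define the shear
\[
Z_\phi(t,y)=(e^{i\phi}y',y'').
\]
For each $t$ it is a volume preserving diffeomorphism, with inverse $Z_{-\phi}$. We shall use the equation
\begin{equation}\label{tw}
\partial_t^2\phi=\partial_r^2\phi+\frac3r\partial_r\phi+\Delta''\phi .
\end{equation}
This is the free wave equation on $\R^4\times\R^{n-2}$ for functions that are radial in the first four variables. In particular, data in $C_c^\infty$ give global smooth solutions, with speed of propagation one.

\begin{proposition}\label{shear}
\textup{(a)} Let $\phi$ solve \eqref{tw} with data in $C_c^\infty$, and put
\[
\Pi_\phi(t,r,y'')=-\int_r^\infty Q_0(\phi,\phi)(t,\varrho,y'')\,\varrho\,d\varrho .
\]
Then
\begin{equation}\label{twid}
\Box Z_\phi+(\nabla Z_\phi)^{-T}\nabla\Pi_\phi=(0,\nabla''\Pi_\phi).
\end{equation}
In particular, $Z_\phi-y$ is an exact solution of \eqref{eq} if $n=2$.

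\textup{(b)} Let $\psi$ be a smooth real function of $(t,y)$ that depends only on $(t,r,y'')$. Assume that $\psi(0)=0$, and that $\partial_t\psi(0)$ is nonzero and supported in the unit ball. For $M\ge1$ put $\sd f(y)=f(y+e_1/M)-f(y)$. There are $t_0\in(0,1)$, $c_0>0$ and a ball $\Omega\subset\{|y|<1\}$ such that, for all large $M$,
\begin{equation}\label{osc}
|\sd^mZ_{M\psi}'|\ge2c_0,\qquad|\sd^m\partial_tZ_{M\psi}'|\ge2c_0M\qquad\text{on }\{t_0\}\times\Omega .
\end{equation}
\end{proposition}

\begin{proof}
(a) We have $\Box e^{i\phi}=e^{i\phi}(i\Box\phi-Q_0(\phi,\phi))$ and $Q_0(\phi,y')=-r^{-1}\partial_r\phi\,y'$. Hence
\[
\Box Z'_\phi=\Big(i\Big(\Box\phi-\frac2r\partial_r\phi\Big)-Q_0(\phi,\phi)\Big)Z_\phi'=-Q_0(\phi,\phi)Z'_\phi .
\]
Since $\Pi_\phi\circ Z_\phi=\Pi_\phi$,
\[
(\nabla Z_\phi)^{-T}\nabla\Pi_\phi=(\nabla\Pi_\phi)\circ Z_\phi=\big(Q_0(\phi,\phi)Z'_\phi,\nabla''\Pi_\phi\big).
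\]
Adding the two identities gives \eqref{twid}.

(b) Let $g=\partial_t\psi(0)$. Since $\partial_1(g^2)\not\equiv0$, there is a point where $g\,\partial_1g\,y'\ne0$. Choose $t_0$ small, and then a small ball $\Omega$ around this point, so that $\partial_t\psi\ne0$, $0<|\partial_1\psi|<\pi$ and $y'\ne0$ on $\{t_0\}\times\overline\Omega$. By Taylor's formula,
\begin{align*}
\sd^mZ'_{M\psi}&=e^{iM\psi}(e^{i\partial_1\psi}-1)^my'+O(M^{-1}),\\
\sd^m\partial_tZ'_{M\psi}&=iM\,\partial_t\psi\;e^{iM\psi}(e^{i\partial_1\psi}-1)^my'+O(1)
\end{align*}
on this set. This proves \eqref{osc}.
\end{proof}

We shall convert \eqref{osc} into lower bounds for norms by means of
\begin{equation}\label{fd}
\|\sd^mf\|_{L^2}\lesssim\sum_\lambda\min\{1,(\lambda/M)^m\}\|P_\lambda f\|_{L^2}\lesssim_\sigma M^{-\sigma}\|f\|_{\dot B^\sigma_{2,\infty}},\qquad f\in L^2,\quad0<\sigma<m .
\end{equation}

For $n\ge3$ the shears are only approximate solutions. We need a stability estimate that is uniform under anisotropic stretching. For $L\ge1$ let
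\[
B=\operatorname{diag}(1,1,L^{-1},\dots,L^{-1}).
\]

\begin{proposition}\label{stab}
Let $\alpha>0$ and $L\ge1$. Let $\tilde x(t,\cdot)$, $t\in I$, be volume preserving diffeomorphisms with $\tilde x-y\in C^\infty(I;H^\infty)$, and let $\nabla\tilde p\in C(I;H^\infty)$. Put $\tilde z=\alpha^{-1}B\tilde x$, and define functions of $(t,z)$ by
\[
\tilde W(t,\tilde z)=\alpha^{-1}\partial\tilde x,\qquad\cR(t,\tilde z)=\alpha^{-1}\big(\Box\tilde x+(\nabla\tilde x)^{-T}\nabla\tilde p\big).
\]
Suppose that $\|\nabla_z\tilde W(t)\|_{W^{m,\infty}}\le\beta$ and $\|\cR(t)\|_{H^m}\le\nu$ on $I$. There is a constant $C_\beta$, depending only on $n$ and $\beta$, with the following property. If $C_\beta\nu\le1$, then the classical solution $x$ with the same data as $\tilde x$ exists on $I$, and
\[
|x'-\tilde x'|+|\partial_tx'-\partial_t\tilde x'|\le C_\beta\,\alpha\nu\qquad\text{on }I\times\R^n .
\]
\end{proposition}

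\begin{proof}
Define $z$ and $W=(W_0,W_1,\dots,W_n)$ from $x$ in the same way, and put $w=W-\tilde W$. Since $\nabla_x=\alpha^{-1}B\nabla_z$, system \eqref{eul} gives, with all gradients taken in $z$,
\begin{align*}
\partial_tw_0+BW_0\cdot\nabla w_0-BW_a\cdot\nabla w_a+B\nabla\varpi&=-Bw_0\cdot\nabla\tilde W_0+Bw_a\cdot\nabla\tilde W_a-\cR,\\
\partial_tw_a+BW_0\cdot\nabla w_a-BW_a\cdot\nabla w_0&=-Bw_0\cdot\nabla\tilde W_a+Bw_a\cdot\nabla\tilde W_0 .
\end{align*}
Here $\alpha^2\varpi$ is the difference of the two Eulerian pressures. All the fields $BW_j$ and $B\tilde W_j$ are divergence free.

Differentiate up to $m$ times, and take the inner product with the same derivative of $(w_0,w_a)$. The pressure term and the terms of order $m+1$ cancel after integration by parts. In every commutator, at least one derivative falls on $W=\tilde W+w$. So the size of $\tilde W$ itself does not enter. Since $B$ has operator norm $1$ and $m>\hn+1$, Moser's inequalities give
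\[
\frac d{dt}\|w\|_{H^m}^2\le C\big(\beta+\|w\|_{H^m}\big)\|w\|_{H^m}^2+C\nu\|w\|_{H^m},\qquad w(0)=0,
\]
with $C=C(n)$. If $\nu$ is small in terms of $\beta$, a continuity argument gives $\|w\|_{H^m}\lesssim_\beta\nu$ on $I\cap[0,T_c)$. Then $\nabla_x(\bar v,\bar F)$ is bounded there, and Lemma \ref{class} shows that $T_c>1$.

Finally, $\partial_tz=BW_0(t,z)$ and $\partial_t\tilde z=B\tilde W_0(t,\tilde z)$. Hence
\[
|\partial_t(z-\tilde z)|\le\|w\|_{L^\infty}+C\beta|z-\tilde z| .
\]
Gronwall's inequality and $x'-\tilde x'=\alpha(z'-\tilde z')$ complete the proof.
\end{proof}

The last proposition shows that an arbitrarily large strain can be small in the critical norm.

\begin{proposition}\label{pre}
Let $A$ be a diagonal matrix with positive diagonal entries and $\det A=1$. Let $1<q\le\infty$ and $\delta>0$. There is a volume preserving diffeomorphism $\Psi_0$ such that $\Psi_0-y\in C_c^\infty$, $\Psi_0(y)=Ay$ near $0$, and $\|\Psi_0-y\|_{B^{n/2+1}_{2,q}}<\delta$.
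\end{proposition}

\begin{proof}
Write $A=e^H$ with $\tr H=0$. Let $\zeta$ be a smooth function supported in the unit ball and equal to $1$ near $\{|y|\le\frac12\}$. The vector field
\[
b^i=\tfrac1n\,\partial_j\Big(\zeta\,\big((Hy)^iy^j-(Hy)^jy^i\big)\Big)
\]
is divergence free, and it equals $Hy$ for $|y|\le\frac12$. Let $\Theta$ be its flow at time $1/J$, where $J$ is a large integer. Then $\Theta(y)=e^{H/J}y$ for $|y|\le\frac14$, and $\|\Theta-y\|_{H^{n+2}}\lesssim_AJ^{-1}$. Put
\[
\Theta_j(y)=4^{-j}\Theta(4^jy),\qquad\Psi_0=\Theta_0\circ\Theta_1\circ\dots\circ\Theta_{J-1}.
\]
The map $\Theta_j$ preserves the ball $\{|y|\le4^{-j}\}$ and is the identity outside it. By induction, $\Theta_0\circ\dots\circ\Theta_{j-1}=e^{jH/J}$ on that ball. Hence $\Psi_0=A$ on $\{|y|\le4^{-J}\}$, and by telescoping
\[
\Psi_0-y=\sum_{j=0}^{J-1}e^{jH/J}(\Theta_j-y).
\]
By scaling, $\|\Psi_0-y\|_{L^2}\lesssim_AJ^{-1}$ and
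\[
\lambda^{\hn+1}\|P_\lambda(\Psi_0-y)\|_{L^2}\lesssim_A\frac1J\sum_{j=0}^{J-1}\min\{4^{-j}\lambda,4^j\lambda^{-1}\}.
\]
The $\ell^q$ norm of the right side is $O(J^{\frac1q-1})$, which tends to $0$ as $J\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm1}, Theorem \ref{thm2} and Theorem \ref{thm3}}

\subsection{Proof of Theorem \ref{thm1}}
We first solve the problem on the unit interval, for data whose large part has low frequency.

\begin{proposition}\label{unit}
For $M\ge1$ and $\gamma\ge0$ there is a dyadic $\varepsilon=\varepsilon(n,\gamma,M)<1$ such that the following holds for every $\theta\in(0,1]$. Put $\kappa=\varepsilon^2$. Let $(U_0,v_0)$ be admissible, with
\begin{equation}\label{hyp}
\|(\nabla U_0,v_0)\|_{\cB^{n/2}}\le M,\qquad\|P_{>\kappa}(\nabla U_0,v_0)\|_{\cB^{n/2}}\le\varepsilon .
\end{equation}
Let
\[
\cY=\big\{U\in X(I):\ \|\partial U(0)-(v_0,\nabla U_0)\|_{\cB^{n/2}}\le\varepsilon,\ \ \|\Box U\|_{\cN^{n/2}}\le\varepsilon\big\}.
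\]
For each admissible $(U_1,v_1)$ with $\|(\nabla U_1-\nabla U_0,v_1-v_0)\|_{\cB^{n/2}}\le\varepsilon$, there is exactly one solution of \eqref{eq} in $\cY$ with these data. Any two solutions $U,V\in\cY$ satisfy
\begin{equation}\label{ulip}
|U-V|_X\le2\|\partial(U-V)(0)\|_{\cB^{n/2}}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof, constants may depend on $M$ but not on $\varepsilon$.

\emph{Step 1: the iteration map.} Put
\[
U_*=P_{\le\kappa}U_0,\qquad v_*=P_{\le\kappa}v_0,\qquad G_*=\nabla U_*,\qquad G_\flat=G_*+t\nabla v_* .
\]
By Proposition \ref{ell}, $\|\cL_{U_0}^{-1}\|_\fA\lesssim1$ and $\|\cL_{U_*}-\cL_{U_0}\|_\fA\lesssim\varepsilon$. For small $\varepsilon$, the inverse $\cK=\cL_{U_*}^{-1}$ therefore exists, with $\|\cK\|_\fA\lesssim1$, and Proposition \ref{key} applies to it. Equation \eqref{red} is equivalent to
\begin{equation}\label{fix}
\Box U=\Phi(U):=-\cK\big((\cL_U-\cL_{U_*})\Box U+\Gamma(U)\big).
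\end{equation}

\emph{Step 2: the coefficients and the null form.} By Bernstein's inequality and \eqref{lin},
\begin{equation}\label{flat}
\|G_*\|_\cS\lesssim1,\qquad\|\nabla v_*\|_\cS+\sup_{t\in I}\|\partial G_\flat\|_{\cB^{n/2}}+\|\Box G_\flat\|_{\cN^{n/2-1}}\lesssim\kappa=\varepsilon^2 .
\end{equation}
Let $U,V\in\cY$ and $G=\nabla U$. By \eqref{hyp} and \eqref{flat},
\begin{equation}\label{close}
\|G\|_\cS\lesssim1,\qquad\|G-G_\flat\|_\cS\lesssim\varepsilon .
\end{equation}

For $a\in\R+C(I;\dot B^{\hn})$, let $\|a\|_\cM$ be the best constant in
\[
\|af\|_{\cN^{n/2-1}}\le\|a\|_\cM\|f\|_{\cN^{n/2-1}},\qquad f\in C(I;\cE).
\]
By Lemma \ref{prod}, $af\in C(I;\cE)$, so this norm is submultiplicative. By \eqref{b1}, $\|a\|_\cM\lesssim\|a\|_\cS$ for $a\in\cS$. By \eqref{U2b}, multiplication by $t$ is bounded on $\cN^{\hn-1}$. Hence
\[
\|G-G_*\|_\cM\lesssim\|G-G_\flat\|_\cS+\|\nabla v_*\|_\cS\lesssim\varepsilon .
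\]
For the polynomials in \eqref{struct}, it follows that
\begin{equation}\label{coef}
\|c(G)\|_\cM\lesssim1,\qquad\|c(G)-c(G_*)\|_\cM\lesssim\varepsilon,\qquad\|c(\nabla U)-c(\nabla V)\|_\cM\lesssim|U-V|_X .
\end{equation}

For $u\in\cS$, \eqref{lin}, \eqref{b3} and \eqref{flat} give
\[
\|Q_0(G_\flat,u)\|_{\cN^{n/2-1}}\lesssim\sup_{t\in I}\|\partial G_\flat\|_{\cB^{n/2}}\|\partial u\|_{\cB^{n/2-1}}\lesssim\varepsilon^2\|u\|_\cS .
\]
Combining this with \eqref{b2} and \eqref{close}, we obtain for all entries of $G$
\begin{equation}\label{null}
\|Q_0(G,u)\|_{\cN^{n/2-1}}\lesssim\varepsilon\|u\|_\cS,\qquad\|Q_0(G,G)\|_{\cN^{n/2-1}}\lesssim\varepsilon^2 .
\end{equation}
For the second bound we wrote $Q_0(G,G)=Q_0(G,G_\flat)+Q_0(G,G-G_\flat)$.

\emph{Step 3: estimates for $\Phi$.} We have
\[
\Phi(U)-\Phi(V)=-\cK\big((\cL_U-\cL_{U_*})\Box(U-V)+(\cL_U-\cL_V)\Box V+\Gamma(U)-\Gamma(V)\big).
\]
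Multipliers of degree $-1$ map $\cN^{\hn-1}$ to $\cN^{\hn}$, and $\nabla$ maps $\cN^{\hn}$ to $\cN^{\hn-1}$. So Proposition \ref{key}, \eqref{struct}, \eqref{coef} and \eqref{null} give
\begin{equation}\label{con}
\|\Phi(U)\|_{\cN^{n/2}}\le C\varepsilon^2,\qquad\|\Phi(U)-\Phi(V)\|_{\cN^{n/2}}\le C\varepsilon|U-V|_X .
\end{equation}

Let $\|\cdot\|_0$ be the norm of $C(I;\dot B^{\hn-1})$. By \eqref{lin}, \eqref{flat} and \eqref{close}, $\sup_t\|G-G_*\|_{\dot B^{n/2}}\lesssim\varepsilon$. Apply Lemma \ref{prod} to \eqref{L1} and to the first expression in \eqref{Gam}. We find that $\Phi(U)\in C(I;\dot B^{\hn-1})$, and that
\begin{equation}\label{aux}
\begin{split}
\|\Phi(U)\|_0&\le C\varepsilon\|\Box U\|_0+C,\\
\|\Phi(U)-\Phi(V)\|_0&\le C\varepsilon\|\Box(U-V)\|_0+C(1+\|\Box V\|_0)|U-V|_X .
\end{split}
\end{equation}
We fix $\varepsilon$ so small that also $C\varepsilon\le\frac12$.

\emph{Step 4: convergence.} Let $U^{(k)}$ have data $(U_1,v_1)$, with $\Box U^{(0)}=0$ and $\Box U^{(k+1)}=\Phi(U^{(k)})$. By \eqref{con}, all iterates lie in $\cY$, and $|U^{(k+1)}-U^{(k)}|_X\le2^{-k}$. By \eqref{aux}, $\|\Box U^{(k)}\|_0\le2C$, and the numbers $d_k=\|\Box(U^{(k+1)}-U^{(k)})\|_0$ satisfy
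\[
d_{k+1}\le\tfrac12d_k+C'2^{-k}.
\]
Thus $\sum d_k<\infty$, and $\Box U^{(k)}$ converges in $C(I;\dot B^{\hn-1})$. By \eqref{U2a} and Fatou's lemma, it converges to the same limit in $\cN^{\hn}$. The corresponding $U\in\cY$ solves \eqref{fix}, and hence \eqref{eq}.

For two solutions in $\cY$, \eqref{con} gives
\[
|U-V|_X\le\|\partial(U-V)(0)\|_{\cB^{n/2}}+\tfrac12|U-V|_X .
\]
This proves \eqref{ulip} and uniqueness in $\cY$.
\end{proof}

We now prove Theorem \ref{thm1}, taking $\gamma=0$.

\emph{Existence.} Under the hypotheses of (a), rescale the data by \eqref{scal} with $\rho=\varepsilon^2/\Lambda$. The new data satisfy \eqref{hyp}. Scaling back, we obtain a solution in $X([0,\varepsilon^2/\Lambda])$. Every datum satisfies these hypotheses for some $M$ and $\Lambda$.

\emph{Uniqueness.} Let $U,V\in X([0,T])$ be solutions with the same Cauchy data at a time $t_1<T$. These data are admissible. By \eqref{U2a}, each term in the sum defining $\|\Box U\|_{N^{n/2}([t_1,t_1+\rho])}$ tends to $0$ with $\rho$, and is at most twice the corresponding term for $[0,T]$. By dominated convergence, the sum tends to $0$. The same is true for $V$. After a time translation and a rescaling with small dyadic $\rho$, the data satisfy \eqref{hyp} and both solutions lie in $\cY$. Hence $U=V$ on $[t_1,t_1+\rho]$. By continuity, two solutions with the same data at $t=0$ agree on $[0,T]$.

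\emph{The maximal solution.} By \eqref{red} and Proposition \ref{ell}, every solution satisfies
\begin{equation}\label{acc}
\Box U(t)=-\cL_{U(t)}^{-1}\Gamma(U)(t).
\end{equation}
The right side is determined by $\partial U(t)$. The norm $N^{\hn}$ is subadditive over adjacent intervals. So solutions on adjacent intervals with matching Cauchy data join to a solution in $X$. This defines $T^*$ and proves (a).

\emph{Dependence on the data.} For $T<T^*$, the set $\{\partial U(t):0\le t\le T\}$ is compact in $\dot B^{\hn}$. Its elements therefore satisfy the hypotheses of (a) with common $M$ and $\Lambda$. Apply Proposition \ref{unit} and \eqref{lin} on finitely many consecutive intervals of length $\varepsilon^2/\Lambda$, each time with the Cauchy data of $U$ in the role of $(U_0,v_0)$. This proves (b). \qed

\subsection{Proof of Theorem \ref{thm2}}
Take $\gamma=s-\hn>0$. For dyadic $\rho$,
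\begin{equation}\label{resc}
\begin{split}
\|f(\rho\,\cdot)\|_{\cB^{n/2}}-\|f\|_{\dot B^{n/2}}&\approx(\theta\rho)^\gamma\|f\|_{\dot H^s},\\
\|P_{>\kappa}\big(f(\rho\,\cdot)\big)\|_{\cB^{n/2}}&\le\|P_{>\kappa/\rho}f\|_{\dot B^{n/2}}+C(\theta\rho)^\gamma\|f\|_{\dot H^s}.
\end{split}
\end{equation}

\emph{Step 1: the time of existence.} Let $\theta=1$ and $f=(\nabla U_0,v_0)$. By the Cauchy--Schwarz inequality,
\[
\|f\|_{\dot B^{n/2}}\lesssim R,\qquad\|P_{>\kappa/\rho}f\|_{\dot B^{n/2}}\lesssim(\rho/\kappa)^\gamma R .
\]
Choose $M=C(1+R)$, then $\varepsilon$ as in Proposition \ref{unit}, and then $\rho=\rho(n,s,R)\le1$ so small that the rescaled data satisfy \eqref{hyp}. Put $T=\rho$. Then $T^*>T$, and $\partial U$ is bounded in $C([0,T];\dot B^{\hn}\cap\dot H^s)$ in terms of $n,s,R$. Two such solutions satisfy
\begin{equation}\label{hi}
\sup_{0\le t\le T}\|\partial(U-V)(t)\|_{\dot B^{n/2}\cap\dot H^s}\lesssim_R\|\partial(U-V)(0)\|_{H^s}.
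\end{equation}
If the rescaled data are within distance $\varepsilon$ in $\cB^{\hn}$, this follows from \eqref{ulip}. Otherwise it follows from the bounds on $U$ and $V$ separately.

\emph{Step 2: low frequencies.} The field $Q_0(F^\sharp,U)$ is a sum of terms $c(G)\,\partial U\,\nabla\partial U$. Hence \eqref{acc}, \eqref{KH}, Proposition \ref{ell} and Lemma \ref{prod} give
\[
\|\Box U(t)\|_{\dot H^\sigma}\lesssim_R\|\partial U(t)\|_{\dot H^{\sigma+1}},\qquad0\le\sigma\le\hn-1 .
\]
For these $\sigma$, the energy inequality for $\Box$ turns a bound for $\partial U$ in $L^\infty\dot H^{\sigma+1}$ into a bound in $C\dot H^\sigma$. Start with $\sigma=\hn-1$, interpolate, and repeat. After finitely many steps we find that $\partial U$ is bounded in $C([0,T];H^s)$, and $\Box U$ in $L^\infty([0,T];L^2)$, in terms of $n,s,R$.

For two solutions,
\[
\Box(U-V)=-\cL_U^{-1}\big((\cL_U-\cL_V)\Box V+\Gamma(U)-\Gamma(V)\big).
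\]
By \eqref{KH}, \eqref{L1} and H\"older's inequality,
\[
\|\Box(U-V)\|_{L^2}\lesssim_R\|\partial(U-V)\|_{L^\infty\cap\dot H^1}\lesssim\|\partial(U-V)\|_{L^2}+\|\partial(U-V)\|_{\dot B^{n/2}}.
\]
The energy inequality, \eqref{hi} and Gronwall's inequality now control $\partial(U-V)$ in $L^2$. Integration in time controls $U-V$ in $L^2$. This proves \eqref{lip}.

\emph{Step 3: regularity up to $T^*$.} Let $T_1<T^*$ and $M=1+\sup_{t\le T_1}\|\partial U(t)\|_{\dot B^{n/2}}$. Let $\varepsilon=\varepsilon(n,\gamma,M)$. By compactness, there is a dyadic $\rho$ such that
\[
\|P_{>\kappa/\rho}\,\partial U(t)\|_{\dot B^{n/2}}\le\varepsilon/2\qquad\text{for all }t\le T_1 .
\]
Suppose that $(U,\partial_tU)(t_1)\in H^{s+1}\times H^s$ for some $t_1\le T_1$. By \eqref{resc}, the rescaled data at time $t_1$ satisfy \eqref{hyp} once $\theta$ is small enough. Proposition \ref{unit}, uniqueness and the argument of Step 2 show that $(U,\partial_tU)\in C([t_1,t_1+\rho];H^{s+1}\times H^s)$. The step $\rho$ does not depend on $t_1$, so finitely many steps cover $[0,T_1]$. \qed

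\subsection{Proof of Theorem \ref{thm3}}
For data in $H^\infty$, Theorem \ref{thm2} shows that the solution of Theorem \ref{thm1} stays in $H^\infty$. It is therefore the classical solution, and $T^*\le T_c$. If $T^*<T_c$, its Sobolev norms would stay bounded up to $T^*$, and Theorem \ref{thm2} would extend it. Thus $T^*=T_c$, and we may work with classical solutions.

In Cases 1 and 2, $M$ is a large parameter. Implicit constants do not depend on $M$ or on the parameters chosen after it. The constants $C_M$ depend on $M$, but not on the later parameters.

\medskip
\emph{Case 1: $n\ge2$ and $0<s<\hn$.} Let $\omega(t,r)$ be a radial free wave on $\R^4$, with $\omega(0)=0$ and $\partial_t\omega(0)\in C_c^\infty$. Put $\psi=\omega(t,r)\chi(y'')$ with $\chi\in C_c^\infty$. We choose $\omega$ and $\chi$ so that Proposition \ref{shear}(b) applies. Let $Y=Z_{M\psi}$, and set
\[
\tilde x(t,y)=B^{-1}Y(t,By),\qquad\tilde p(t,y)=\Pi(t,By),\qquad\Pi=-M^2\int_r^\infty\big((\partial_t\psi)^2-(\partial_r\psi)^2\big)\varrho\,d\varrho .
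\]
We use Proposition \ref{stab} with $\alpha=1$, so that $\tilde z=Y(t,By)$. The components $\tilde W''$ are constant. The components of $\tilde W'\circ Y$ are first derivatives of $Y'$, multiplied by $1$ or $L^{-1}$. For each fixed $y''$, we apply \eqref{twid} in dimension two, and obtain
\[
\cR\circ Y=\big(-L^{-2}\Delta''Y',\ L^{-1}\nabla''\Pi\big).
\]
Hence the hypotheses of Proposition \ref{stab} hold with $\beta=C_M$ and $\nu=C_M/L$. (If $n=2$, then $\cR=0$.)

Choose $L$ large in terms of $M$. Then the classical solution $x=y+U$ with the data of $\tilde x$ exists on $I$. By \eqref{osc},
\[
|\sd^mU|\ge c_0,\qquad|\sd^m\partial_tU|\ge c_0M\qquad\text{on }\{t_0\}\times B^{-1}\Omega .
\]
The set $B^{-1}\Omega$ has measure $L^{n-2}|\Omega|$. Since $s+1<m$, \eqref{fd} gives
\[
\min\big\{\|U(t_0)\|_{\dot B^{s+1}_{2,\infty}},\ \|\partial_tU(t_0)\|_{\dot B^s_{2,\infty}}\big\}\gtrsim M^{s+1}L^{\frac{n-2}2}.
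\]
At the initial time, $U(0)=0$ and $\partial_tU(0)=(iM\partial_t\psi(0,By)y',0)$. Thus
\[
\|\partial_tU(0)\|_{H^m}\lesssim ML^{\frac{n-2}2}.
\]

Define $\rho\le1$ by $\rho^{\hn-s}L^{\frac{n-2}2}=M^{-1-\frac s2}$, and consider the solution $U_{1/\rho}$. Its data have $B^{s+1}_{2,1}\times B^s_{2,1}$ norm $\lesssim M^{-s/2}$. At the time $t_*=\rho t_0$, both norms in (a) are $\gtrsim M^{s/2}$. Since $\rho\to0$ as $M\to\infty$, it suffices to take $M$ large.

\medskip
\emph{Case 2: $n\ge3$, $s=\hn$ and $q>1$.} We choose, in this order, a large $M$, a large integer $K$, a deformation $\Psi_0$, and a small $\rho$.

Let $\psi$ solve \eqref{tw}, with data as in Proposition \ref{shear}(b). Put
\[
\phi(t,y)=M\sum_{j=1}^K\psi(t,y-5je_n),\qquad Z=Z_\phi,\qquad\Sigma=\bigcup_{j=1}^K\{|y-5je_n|\le2\}.
\]
The translations are in $y''$, so $\phi$ also solves \eqref{tw}. The $K$ balls are disjoint. For $t\in I$, the functions $\phi$ and $\Pi_\phi$ are supported in $\Sigma$, and $Z$ preserves each ball. Set
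\[
\alpha=M^{-1-\frac s2}K^{-\frac12},\qquad L=\alpha^{-\frac n{n-2}},\qquad A=\alpha B^{-1}.
\]
Then $\det A=\alpha^nL^{n-2}=1$. Let $\Psi_0$ be given by Proposition \ref{pre}, with $\delta/2$ in place of $\delta$. Let $\Psi(t,y)$ be the classical motion with initial position $\Psi_0$ and zero initial velocity, and let $p$ be its pressure. For small $\rho$, the rescaled motion $\Psi^\rho(t,y)=\rho^{-1}\Psi(\rho t,\rho y)$ is defined for $t\in I$. As $\rho\to0$,
\begin{equation}\label{blow}
\Psi^\rho\to Ay,\qquad\nabla p_\rho\to0\qquad\text{in }C^\infty_{\rm loc}(I\times\R^n).
\end{equation}
Our approximate solution is
\[
\tilde x(t,y)=\Psi^\rho(t,Z(t,y)),\qquad\tilde p(t,y)=p_\rho(t,Z(t,y))+\alpha^2\Pi_\phi(t,y).
\]

We check the hypotheses of Proposition \ref{stab}. Here $\tilde z=A^{-1}\tilde x$ has Jacobian $1$. For $y\notin\Sigma$, the pair $(\tilde x,\tilde p)$ is the exact solution $(\Psi^\rho,p_\rho)$. At the corresponding points $z$ we have $\cR=0$ and
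\[
\tilde W(t,z)=\alpha^{-1}(\bar v,\bar F)(\rho t,\rho Az),
\]
where $(\bar v,\bar F)$ is the Eulerian form of $\Psi$. So the derivatives of $\tilde W$ of orders $1,\dots,m+1$ tend to $0$ there, uniformly, as $\rho\to0$.

For $y\in\Sigma$ we use \eqref{blow}. All $z$-derivatives of $\tilde W$ and $\cR$, evaluated at $\tilde z(t,y)$, converge uniformly on $I\times\Sigma$ to those of the pair $(AZ,\alpha^2\Pi_\phi)$. For this pair $\tilde z=Z$, and \eqref{twid} gives
\[
\tilde W\circ Z=(\partial Z',\,L\,\partial y''),\qquad\cR=(0,\,L^{-1}\nabla''\Pi_\phi).
\]
The large component $L\,\partial y''$ is constant. On each ball, $Z$ is a translate of $Z_{M\psi}$. For all sufficiently small $\rho$, the hypotheses therefore hold with
\[
\beta=C_M,\qquad\nu=C_MK^{\frac12}L^{-1}\le C_M\,\alpha^{\frac2{n-2}}.
\]
Since $\alpha\to0$ as $K\to\infty$, we can fix $K$ at the outset so that $C_\beta\nu\le\min\{1,2^{-m-1}c_0\}$.

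By Proposition \ref{stab}, the classical solution $x=y+U$ with the data of $\tilde x$ exists on $I$. By \eqref{blow}, $\tilde x'\to\alpha Z'$ in $C^1_{\rm loc}$. For small $\rho$, \eqref{osc} thus gives
\[
|\sd^mU|\ge c_0\alpha,\qquad|\sd^m\partial_tU|\ge c_0\alpha M\qquad\text{on }\{t_0\}\times\bigcup_{j=1}^K(\Omega+5je_n).
\]
By \eqref{fd},
\begin{equation}\label{big}
\min\big\{\|U(t_0)\|_{\dot B^{s+1}_{2,\infty}},\ \|\partial_tU(t_0)\|_{\dot B^s_{2,\infty}}\big\}\gtrsim M^{s+1}\alpha K^{\frac12}=M^{\frac s2}.
\end{equation}
At the initial time, $x(0)=\Psi^\rho(0)$. For small $\rho$ we have $\Psi^\rho(0,y)=Ay$ near $\Sigma$. Hence
\[
\partial_tU(0)=\alpha\,(i\partial_t\phi(0)y',0),\qquad\|\partial_tU(0)\|_{H^m}\lesssim\alpha MK^{\frac12}=M^{-\frac s2}.
\]

Finally, consider the solution $U_{1/\rho}$. Its initial displacement is $\Psi_0-y$, which has $B^{s+1}_{2,q}$ norm less than $\delta/2$. The rescaling preserves the homogeneous critical norms up to constants, and it decreases the $L^2$ norm. So the initial velocity has $B^s_{2,1}$ norm $\lesssim M^{-s/2}$, and \eqref{big} holds for $U_{1/\rho}$ at the time $t_*=\rho t_0$. With $M$ large and $\rho<\delta$, this completes the proof of (a).

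\medskip
\emph{Case 3: $n=2$ and $s=1$.} By Proposition \ref{shear}(a), each radial free wave $\phi$ on $\R^4$ with data in $C_c^\infty$ gives a global solution $Z_\phi-y$. The quantity $E(\phi)=\|\nabla\partial\phi(t)\|_{L^2(\R^4)}$ is conserved. By Hardy's inequality on $\R^4$ and the bound $r^2|\partial_r\phi|^2\le2\int_0^\infty|\partial_r\phi\,\partial_r^2\phi|\varrho^2d\varrho$,
\[
\|\partial\phi\|_{L^2(\R^2)}+\|r\nabla\partial\phi\|_{L^2(\R^2)}+\|r\partial_r\phi\|_{L^\infty}\lesssim E(\phi).
\]
Differentiating $Z_\phi=e^{i\phi}y$ twice gives
\[
\partial_a\partial Z_\phi=e^{i\phi}\big(i\,\partial_a\phi\,\partial y+i\,\partial\phi\,\partial_ay+i\,y\,\partial_a\partial\phi-y\,\partial_a\phi\,\partial\phi\big).
\]
Hence, if $E(\phi),E(\varphi)\le1$, then at each time
\begin{equation}\label{2d}
\begin{split}
\|\nabla\partial Z_\phi\|_{L^2(\R^2)}&\lesssim E(\phi),\\
\|\nabla\partial(Z_{\phi+\varphi}-Z_\phi)\|_{L^2(\R^2)}&\lesssim E(\varphi)+\|\varphi(t)\|_{L^\infty}.
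\end{split}
\end{equation}

Let $\chi(r)$ be smooth, with $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge2$. Let $\omega$ be the radial free wave on $\R^4$ with data $(\chi,0)$. It satisfies the dispersive bound $\|\omega(t)\|_{L^\infty}\lesssim(1+|t|)^{-3/2}$. For a small fixed $a>0$, put
\[
\omega_j(t,r)=\omega\big(2^j(t-1),2^jr\big),\qquad\phi_k=a\,\omega_{k+1},\qquad\varphi_k=\frac\pi k\sum_{j=1}^k\omega_j .
\]
By scaling, $E(\phi_k)=aE(\omega)$. At $t=1$, the derivatives of the $\omega_j$ are supported in annuli with disjoint interiors, so $E(\varphi_k)\lesssim k^{-1/2}$. The dispersive bound gives $\|\varphi_k(0)\|_{L^\infty}\lesssim k^{-1}$.

Consider the solutions $Z_{\phi_k}-y$ and $Z_{\phi_k+\varphi_k}-y$. Their data at $t=0$ are supported in $\{|y|\le2\}$. By \eqref{2d} and Poincar\'e's inequality, these data have $H^2\times H^1$ norm less than $\delta$ when $a$ is small and $k$ is large, and their difference tends to $0$.

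At $t=1$, the function $\phi_k$ is supported in $\{r\le2^{-k}\}$. On this disc $\varphi_k=\pi$, so that $Z_{\phi_k+\varphi_k}=-Z_{\phi_k}$. Therefore
\[
\|\nabla^2(Z_{\phi_k+\varphi_k}-Z_{\phi_k})(1)\|_{L^2}\ge2\|\nabla^2Z_{\phi_k}(1)\|_{L^2}=2\|\nabla^2(e^{ia\chi}y)\|_{L^2}>0 .
\]
Let $U_k$ and $V_k$ be these two solutions, rescaled by \eqref{scal} with $\rho=k$. The rescaling preserves $\|\nabla\partial U\|_{L^2}$ and decreases the lower order norms. This proves (b), with $t_k=1/k$. \qed

\begin{thebibliography}{99}

\bibitem{AK} L. Andersson and L. Kapitanski, \emph{Cauchy problem for incompressible neo-Hookean materials}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2111.03955.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Grundlehren Math. Wiss. 343, Springer, 2011.

\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015), 97--157.

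\bibitem{CH} T. Candy and S. Herr, \emph{On the division problem for the wave maps equation}, Ann. PDE 4 (2018), Paper No. 17; arXiv:1807.02066.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{DG} P. D'Ancona and V. Georgiev, \emph{On the continuity of the solution operator to the wave map system}, Comm. Pure Appl. Math. 57 (2004), 357--383.

\bibitem{Da} R. Danchin, \emph{Well-posedness in critical spaces for barotropic viscous fluids with truly not constant density}, Comm. Partial Differential Equations 32 (2007), 1373--1397.

\bibitem{ES} D. G. Ebin and R. A. Saxton, \emph{The initial-value problem for elastodynamics of incompressible bodies}, Arch. Rational Mech. Anal. 94 (1986), 15--38.

\bibitem{Gi} M. Giardi, \emph{Ideal MHD below the classical well-posedness threshold}, arXiv:2609.01093.

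\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{Lei} Z. Lei, \emph{Global well-posedness of incompressible elastodynamics in two dimensions}, Comm. Pure Appl. Math. 69 (2016), 2072--2106.

\bibitem{Luo} X. Luo, \emph{Illposedness of incompressible fluids in supercritical Sobolev spaces}, arXiv:2404.07813.

\bibitem{ST} T. C. Sideris and B. Thomases, \emph{Global existence for three-dimensional incompressible isotropic elastodynamics}, Comm. Pure Appl. Math. 60 (2007), 1707--1730.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.

\bibitem{Ta} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001), 37--77.

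\bibitem{Wang} X. Wang, \emph{Global existence for the 2D incompressible isotropic elastodynamics for small initial data}, Ann. Henri Poincar\'e 18 (2017), 1213--1267.

\bibitem{Z} H. Zhang, \emph{Local well-posedness for incompressible neo-Hookean elastic equations in almost critical Sobolev spaces}, arXiv:2308.07739.

\bibitem{ZZ} Z. Zhang and Y. Zhou, \emph{Global well-posedness for incompressible Hookean elastodynamics in the critical Besov spaces}, arXiv:2407.19238.

\end{thebibliography}
\end{document}
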